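\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=2.7cm,a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\cir}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\DD}{\mathbf D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\subjclass[2020]{35Q55, 35Q60}
\keywords{Landau-Lifshitz-Gilbert equation, Schr\"odinger maps, inviscid limit, critical Besov spaces, self-similar solutions}

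\title[Landau-Lifshitz-Gilbert equation]{The inviscid limit for the Landau-Lifshitz-Gilbert equation in the full scale of critical Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge2$ we solve the Landau-Lifshitz-Gilbert equation globally, uniformly in the damping $\e\in[0,1]$, for data that are small in $\dot B^{n/2}_{2,\infty}$. The threshold depends only on $n$, and the $\dot H^{n/2}$ norm may be large or infinite. This is new also for Schr\"odinger maps. If the data lie in $\dot B^{n/2}_{2,q}$ with $q<\infty$, the solutions converge in that space to the Schr\"odinger map, uniformly on $[0,T]$ as $\e T\to0$. For $q=\infty$ we determine exactly when such convergence holds.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Landau-Lifshitz-Gilbert (LLG) equation
\begin{equation}\label{eq:LLG}
\p_ts=s\times\Delta s-\e s\times(s\times\Delta s),\qquad s(0)=s_0,
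\end{equation}
for maps $s:[0,\infty)\times\R^n\to\cir^2$, with damping $0\le\e\le1$. For $\e=0$ it is the Schr\"odinger map equation. Weak solutions are defined through the equivalent form
\begin{equation}\label{eq:div}
\p_ts=\nabla\cdot(s\times\nabla s+\e\nabla s)+\e|\nabla s|^2s .
\end{equation}
The scaling $s(\la^2t,\la x)$ preserves the equation and the $\dot B^{n/2}_{2,q}$ seminorms
\[
[f]_q=\big\|\big(\la^{n/2}\norm{P_\la f}_{2}\big)_{\la\in2^{\mathbb Z}}\big\|_{\ell^q},\qquad 1\le q\le\infty .
\]
The case $q=2$ is $\dot H^{n/2}$, and $q=\infty$ is the weakest.

Guo and Huang \cite{GH} proved uniform global well-posedness and the inviscid limit $\e\to0$ for $n\ge3$ and $[s_0]_1$ small. For fixed $\e>0$, parabolic methods reach larger spaces \cite{Mel,LLW,GL}, but the smallness they require depends on $\e$.

For $\e=0$, global solutions were obtained for small $[s_0]_1$ and $n\ge3$ by Ionescu--Kenig \cite{IK} and Bejenaru \cite{Bej}. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} treated small $[s_0]_2$ and $n\ge2$, with continuous dependence in $\dot H^{n/2}\cap\dot H^{n/2-1}$. The results closest to ours are those of Dodson \cite{Dod} for $n\ge3$ and Dodson--Marzuola \cite{DM} for $n=2$ (the latter for compact K\"ahler targets). They assume that $[s_0]_2$ is finite and that $[s_0]_\infty$ lies below a threshold \emph{depending on $[s_0]_2$}.

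We remove this dependence and the finiteness of $[s_0]_2$, uniformly in $\e$. Let
\[
\mathcal D=\{s_0\in L^\infty(\R^n;\cir^2):\ [s_0]_\infty\le\delta_0\}.
\]
No limit at spatial infinity is prescribed.

\begin{thm}\label{thm:main}
Let $n\ge2$. There are $\delta_0,C>0$, depending only on $n$, and maps $\cS_\e$, $0\le\e\le1$, that assign to each $s_0\in\mathcal D$ a global weak solution $s^\e=\cS_\e s_0\in C([0,\infty);L^2_{loc})$ of \eqref{eq:LLG}, with $\nabla s^\e\in L^2_{loc}([0,\infty)\times\R^n)$. They have the following properties for $1\le q\le\infty$.
\begin{enumerate}
\item[(a)] $\sup_{t}[s^\e(t)]_q\le C[s_0]_q$. If $s_0\in Q+H^\infty$ with $Q\in\cir^2$, then $s^\e$ belongs to $C([0,\infty);Q+H^\infty)$ and is the classical solution.
\item[(b)] $\sup_t\norm{(\cS_\e s_0-\cS_\e s_0')(t)}_{2}\le C\norm{s_0-s_0'}_2$ for $s_0,s_0'\in\mathcal D$.
\item[(c)] $\norm{s^\e(t)-s^{\e'}(t)}_{\dot B^{n/2-1}_{2,q}}\le C\sqrt t\,|\sqrt\e-\sqrt{\e'}|\,[s_0]_q$.
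\item[(d)] Let $q<\infty$ and $[s_0]_q<\infty$. Then $t\mapsto s^\e(t)$ is continuous for $[\,\cdot\,]_q$, and
\[
\sup_{0\le t\le T}[s^\e(t)-s^0(t)]_q\to0\quad\text{as }\e T\to0 .
\]
If $\e_j\to\e$, and $s_{0,j}\in\mathcal D$ tends to $s_0$ for $[\,\cdot\,]_q$ and in $L^2_{loc}$, then $\cS_{\e_j}s_{0,j}\to s^\e$ in the same sense, uniformly on bounded time intervals.
\end{enumerate}
\end{thm}

For example, when $n=2$, (c) reads $\norm{s^\e(t)-s^0(t)}_2\le C\sqrt{\e t}\,\norm{\nabla s_0}_2$, and the energy may be arbitrarily large. Neither the condition $q<\infty$ nor the time scale in (d) can be improved.

\begin{thm}\label{thm:sharp}
Let $s_0\in\mathcal D$ and $T>0$. Then $\sup_{t\le T}[s^\e(t)-s^0(t)]_\infty\to0$ as $\e\to0$ if and only if $\la^{n/2}\norm{P_\la s_0}_2\to0$ as $\la\to\infty$. Moreover, there is $K=K(s_0)$ such that $\sup_{t\le K/\e}[s^\e(t)-s^0(t)]_\infty\ge C^{-1}[s_0]_\infty$ for all $\e\in(0,1]$.
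\end{thm}

The class $\mathcal D$ contains data that are homogeneous of degree zero. We therefore obtain self-similar Schr\"odinger maps without symmetry; equivariant ones in the plane were studied in \cite{GSZ}.

\begin{cor}\label{cor:ss}
Let $\Omega:\cir^{n-1}\to\cir^2$ be sufficiently close to a constant in $C^n$. For each $\e\in[0,1]$ the datum $\Omega(x/|x|)$ gives a solution $F_\e(x/\sqrt t)$ of \eqref{eq:LLG}, and $\norm{F_\e-F_0}_{\dot B^{n/2-1}_{2,\infty}}\le C\sqrt\e$.
\end{cor}

Rough solutions are obtained as limits of smooth ones. We do not claim uniqueness among all weak solutions, nor the Lipschitz dependence in the critical norm that \cite{GH} has for $q=1$, $n\geq3$. Some restriction on the data is necessary, since planar Schr\"odinger maps can blow up \cite{MRR}.

As in \cite{BIKT}, we estimate the linearized equation in a moving frame. We pass to rough data by frequency envelopes, following \cite{Tao2,Tat}. Our frame is a variant of Tao's caloric gauge \cite{TaoCal}, with the harmonic map heat flow replaced by mollification and projection to the sphere. This gives an explicit formula for the connection. Bilinear estimates come from density-flux identities, an idea of Planchon--Vega \cite{PV} that was developed in \cite{Dod,IT,DM}. These identities are insensitive to the damping.

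The main difficulty is that each frequency scale of the connection contributes an error of size $[s_0]_\infty^2$, and there are infinitely many scales. The low frequencies of the connection must therefore stay in the linear operator. We prove the $L^4$ Strichartz estimate for this operator, including the case $n=2$, by decomposing $\phi(x)\phi(y)$ according to the relative frequency of the two variables (Lemma \ref{lem:L4}).

\section{Definitions and Notations}

Implicit constants depend only on $n$ and on the number of derivatives taken. They never depend on $\e$ or on the time interval $I=[0,T]$. We put $z=\e+i$. The letters $\la,\mu,\nu,\ell$ denote elements of $2^{\mathbb Z}$, and $\iint$ denotes integration over time and space.

Fix a smooth radial $\chi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le r}=\chi(D/r)$ for real $r>0$, and $P_\la=P_{\le\la}-P_{\le\la/2}$. By $P_{\sim\la}$ we mean a sum of boundedly many $P_\mu$ with $\mu\sim\la$. Put $\omega(\la,\mu)=\min(\la/\mu,\mu/\la)$. The envelope of a bounded sequence, and of a function, is
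\[
x^*_\la=\sup_\mu\omega(\la,\mu)^{1/4}x_\mu,\qquad c_\la[f]=\big(\la^{n/2}\norm{P_\la f}_2\big)^*.
\]
Then $x^{**}=x^*$ and $\norm{c[f]}_{\ell^q}\sim[f]_q$.

Let $K_\nu(x)=c_n\nu^n\langle\nu x\rangle^{-n-1}$ be the Poisson kernel, and $k_\nu$ its one-dimensional version. We have $K_\nu*K_\mu\sim K_{\min(\nu,\mu)}$, and $K_\nu\le(\mu/\nu)K_\mu$ for $\nu\le\mu$. If $f$ has frequency $\les\mu$, then
\[
|\nabla^kf|\les\mu^kK_\mu*|f|,\qquad |f|^2\les K_\mu*|f|^2 .
\]

A \emph{weight of speed $V$} is a function $0\le\rho\in C(\R;L^1_x)$ such that
\[
\p_t\rho+\nabla\cdot j=g\qquad\text{with } |j|\le V\rho,\quad g\in L^1_{t,x}.
\]
Its size is $|\rho|_V=\norm\rho_{L^\infty_tL^1_x}+\inf\norm g_{L^1_{t,x}}$. Let $\kappa$ be a small dyadic constant, fixed in Section 3. For functions on $I\times\R^n$, extended by zero, define
\begin{align*}
\norm v_{X_\la}^2&=\sup\Big\{\la\nu^{1-n}\iint(K_\nu*\rho)|v|^2:\ \nu\le\la,\ |\rho|_{\kappa\la}\le1\Big\},\\
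\norm v_{W_\la}^2&=\inf\big\{|\rho|_{\la/\kappa}:\ |v|^2\le K_\la*\rho\big\},\\
\norm v_{S_\la}&=\norm v_{L^\infty_tL^2_x}+\sqrt\e\la\norm v_{L^2_{t,x}}+\la^{-\frac{n-2}4}\norm v_{L^4_{t,x}}+\la^{-\frac{n-1}2}\norm v_{L^4_tL^\infty_x}\\
&\quad+\norm v_{X_\la}+\norm v_{W_\la},\\
\norm f_{N_\la}&=\sup_{\norm v_{S_\la}\le1}\iint|f||v|,\qquad
\norm G_{M_\la}=\sup_{\norm v_{S_\la}\le1}\norm{Gv}_{L^2_{t,x}} .
\end{align*}
We omit the index when $\la=1$; scaling reduces to this case. These norms are monotone in the modulus and invariant under translations and time reversal. Hence convolution with a finite measure is bounded on each of them. The map $v\mapsto(K_\nu*|v|^2)^{1/2}$ does not increase the $X_\la$ or $M_\la$ norm. The definitions give, for $\mu\le\kappa^2\la$ and any $\nu$,
\begin{equation}\label{eq:bil}
\iint(K_\nu*|u|^2)|v|^2\les\min(\nu,\mu)^{n-1}\la^{-1}\norm u_{W_\mu}^2\norm v_{X_\la}^2 .
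\end{equation}
Also $\norm v_{X_\la}\les\la\norm v_{L^2_{t,x}}$. If $v$ has frequency $\les\la$, then Bernstein's inequality and the stationary weight $\sup_t|v|^2$ give
\begin{equation}\label{eq:short}
\norm v_{S_\la}\les(1+\la^2T)^{1/2}\big(\norm{v(0)}_2+\norm{\p_tv}_{L^1_tL^2_x}\big).
\end{equation}

We shall often use the product estimate
\begin{equation}\label{eq:prod}
\norm{P_\la(gP_\mu h)}_2\les(\norm g_\infty+[g]_\infty)\,\omega(\la,\mu)^{n/2}\norm{P_\mu h}_2 .
\end{equation}
For $\mu\ll\la$ it follows by replacing $g$ with $P_{\sim\la}g$ and using Bernstein's inequality. The case $\mu\gg\la$ is dual, and the case $\mu\sim\la$ is trivial.

For $k\ge n$, let $\cE^k$ be the Banach algebra with norm $\norm u_\infty+[u]_\infty+\norm{\nabla^ku}_2$. Let $\cF^k$ consist of the $h\in L^{2n}$ with $\norm h_{\dot B^{n/2-1}_{2,\infty}}+\norm{\nabla^kh}_2<\infty$. By \eqref{eq:prod} and Moser's inequality, $\cF^k$ is an ideal of $\cE^k$. It contains $H^k$ and $\nabla\cE^{k+1}$. A map is \emph{regular} if it lies in every $\cE^k$.

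\begin{lem}\label{lem:moll}
Let $|u|\le1$, $[u]_\infty\le1$ and $U(r)=P_{\le r}u$. Suppose $|U(r)|\ge1/2$ for $r\le R$. Then for $r\le R$ the map $\sigma(r)=U(r)/|U(r)|$ is regular, and
\[
c_\la[\sigma(r)]\les c_\la[u],\qquad\norm{r\p_r\sigma}_2\les r^{-n/2}[u]_\infty .
\]
If $|u|=1$ and $[u]_\infty$ is small, the hypothesis holds for all $R$.
\end{lem}

\begin{proof}
For $r\sim\mu$ we have $\norm{\nabla^kU}_\infty\les\mu^k$, and so $\norm{\nabla^kr\p_r\sigma}_2\les\mu^k\norm{P_{\sim\mu}u}_2$. Since $P_\la\sigma(r)\to0$ uniformly as $r\to0$, integration in $r$ gives
\begin{equation}\label{eq:moll}
\norm{P_\la\sigma(r)}_2\les_k\sum_{\mu\les r}\min(1,\mu/\la)^k\norm{P_\mu u}_2 .
\end{equation}
This proves the first claims. If $|u|=1$, average $|U(r,x)-u(y)|$ over $|y-x|<1/r$ to get
$1-|U|\les r^{-1}\norm{\nabla U}_\infty+r^{n/2}\norm{u-U}_2\les[u]_\infty$.
\end{proof}

We only need the local theory for $\e>0$, where it is classical.

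\begin{lem}\label{lem:local}
Let $\e>0$ and let $s_0:\R^n\to\cir^2$ be regular. Then \eqref{eq:LLG} has a unique maximal regular solution. It is smooth in $t$, with $\p_ts$ in every $\cF^k$, and it continues as long as $\norm{\nabla s}_\infty+[s]_\infty$ stays bounded. If $\e$ and $s_0$ depend smoothly on a parameter $\theta$, with $\p_\theta s_0$ in every $\cF^k$, then so does $s$, and $\p_\theta s\in C^1_t\cF^k$.
\end{lem}

\begin{proof}
The right side $\mathcal N(s)$ of \eqref{eq:div} is a continuous polynomial map $\cE^{k+2}\to\cF^k$. Since $(s\times V)\cdot V=0$, Moser's inequalities and the dissipation give, for $k\ge n+2$,
\[
\tfrac d{dt}\norm{\nabla^ks}_2^2\le C(\e,k,\norm s_{W^{1,\infty}})\norm s_{\cE^k}^2,\qquad
\norm{\p_ts}_{\cE^n}\le C(\norm s_{\cE^{n+2}}).
\]
Both bounds hold uniformly in $r$ for the ordinary differential equations $\p_ts=P_{\le r}\mathcal N(P_{\le r}s)$. Arzel\`a--Ascoli yields a local solution, and the first bound yields the continuation criterion. The function $h=|s|^2-1$ solves $\p_th=\e\Delta h+2\e|\nabla s|^2h$, so it vanishes. Differences of solutions and derivatives in $\theta$ solve linear systems
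\begin{equation}\label{eq:linpar}
\p_tV=\nabla\cdot(\e\nabla V+s\times\nabla V)+b_1\nabla V+b_0V+F
\end{equation}
with regular coefficients. The same two estimates bound $V$ in $L^\infty_t\cF^k$ by $V(0)\in\cF^k$ and $F\in L^1_t\cF^k$. This gives uniqueness and smooth dependence.
\end{proof}

\section{Uniform linear estimates}

A real vector field $B=\sum_{\mu\le1/16}B_\mu$ on $I\times\R^n$ is \emph{admissible of size $b$} if $B_\mu$ has spatial frequency $|\xi|\le4\mu$ and
\begin{equation}\label{eq:adm}
\norm{B_\mu}_{L^\infty_{t,x}}\le b\mu,\qquad
\iint(K_\nu*|B_\mu|)|v|^2\le b(\nu/\mu)^{1/2}\norm v_X^2\quad(\nu\le\mu).
\end{equation}
The second bound is not summable in $\mu$ when $\nu=\mu$. Throughout this section $b$ is sufficiently small, and all solutions lie in $W^{1,1}(I;L^2)$.

\begin{prop}[Linear estimate]\label{prop:lin}
Let $B$ be admissible and let $\phi$ have frequency in $\{1/2\le|\xi|\le2\}$. Then
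\[
\norm\phi_S\les\norm{\phi(0)}_2+\norm{(\p_t-z\Delta+B\cdot\nabla)\phi}_N .
\]
\end{prop}

Let $\widetilde P=P_{\le4}-P_{\le1/8}$ and $\mathcal A=\{1/8\le|\xi|\le8\}$. Put
\[
\cT_\mu=\widetilde P\big(B_\mu\cdot\nabla+\tfrac12\nabla\cdot B_\mu\big)\widetilde P,\qquad
L_\nu=\p_t-z\Delta+\sum_{\mu\le\min(\nu,1)/16}\cT_\mu,\qquad L=L_1 .
\]
The operator $\cT_\mu$ moves frequencies by at most $4\mu$, and its output has frequency in $\mathcal A$. Its kernel is real and antisymmetric, with
\begin{equation}\label{eq:ker}
|T_\mu(t,x,x')|\les_N b\mu\langle x-x'\rangle^{-N}.
\end{equation}

We also let these operators act on functions $\Psi(t,x,y)$ on $I\times\R^{2n}$. There $\Delta=\Delta_x+\Delta_y$, $\cT_\mu=\cT_\mu^x+\cT_\mu^y$, and
\[
\norm\Psi_X=\big\|\norm\Psi_{L^2_y}\big\|_X+\big\|\norm\Psi_{L^2_x}\big\|_X .
\]
In both settings $\norm\Psi_E=\norm\Psi_{L^\infty_tL^2}+\sqrt\e\norm\Psi_{L^2_tL^2}$. We say that $\Psi(x,y)$ has \emph{width} $\nu$ if its Fourier transform is supported in $|\xi-\eta|\les\nu$. In that case
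\begin{equation}\label{eq:width}
|\Psi(x,y)|^2\les\int K_\nu(h)|\Psi(x-h,y+h)|^2dh .
\end{equation}
Functions on $\R^n$ are given width $\infty$.

\begin{lem}\label{lem:T}
Let $\Phi,\Psi$ have widths $\nu_1,\nu_2$. Let $\cM$ be convolution with a measure $\pi$ such that $\int|h|\,d|\pi|\les1/\nu$. Then
\begin{align}
\iint|\cT_\mu\Phi||\Psi|&\les b\min(1,\nu_1/\mu)^{\frac14}\min(1,\nu_2/\mu)^{\frac14}\norm\Phi_X\norm\Psi_X,\label{eq:T1}\\
\iint|[\cT_\mu,\cM]\Phi||\Psi|&\les b(\mu/\nu)\min(1,\nu_2/\mu)^{\frac14}\norm\Phi_X\norm\Psi_X.\label{eq:T2}
\end{align}
\end{lem}

\begin{proof}
The operator $\cT_\mu^x$ is a sum of terms $Q_1B_\mu Q_2$, where the $Q_i$ are convolutions with Schwartz functions. By Cauchy--Schwarz and translation invariance, \eqref{eq:T1} reduces to
\[
\iint|B_\mu|\norm\Psi_{L^2_y}^2\les b\min(1,\nu_2/\mu)^{1/2}\norm\Psi_X^2 .
\]
This follows from \eqref{eq:adm}. We use $|B_\mu|\les K_\mu*|B_\mu|$ if $\nu_2\ge\mu$, and \eqref{eq:width} otherwise.

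The commutator is an integral against $\pi$ of terms of the same type, with $\Phi$ translated and $B_\mu$ replaced by $B_\mu-B_\mu(\cdot-h)$. This difference is the convolution of $B_\mu$ with a kernel of mass $\les\mu|h|$. Hence \eqref{eq:T2} follows.
\end{proof}

\begin{lem}\label{lem:flux}
Let $d\in\{n,2n\}$, $\mathbf n\in\cir^{d-1}$, $\ell'\le\ell\le32$ and $\nu\le32\ell$. Let $\Psi$ on $I\times\R^d$ have frequency in $\{|\zeta|\le16,\ \ell/16\le\zeta\cdot\mathbf n\le8\ell\}$. Let $\rho$ be a one-dimensional weight with $|\rho|_{\kappa\ell}\le1$. Then
\[
\ell\iint(k_{\ell'}*\rho)(t,\mathbf x\cdot\mathbf n)\,|\Psi|^2\les\norm\Psi_E^2+\iint|L_\nu\Psi||\Psi| .
\]
\end{lem}

\begin{proof}
Changing $\ell'$ by a fixed factor, we may assume that $\ell'/\ell$ is small. Put $w=k_{\ell'}*\rho$ and $a(t,y)=\int_{-\infty}^yw$. Then
\[
0\le a\le1,\quad|\p_ta|\le\kappa\ell w+\norm{g(t)}_1,\quad|w'|\les\ell'w,\quad w(y+h)\les\langle\ell'h\rangle^2w(y).
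\]
Regard $a$ and $w$ as functions of $\mathbf x\cdot\mathbf n$, and let $\cT$ be the sum of the $\cT_\mu$ that occur in $L_\nu$. We have
\begin{align*}
\frac d{dt}\int a|\Psi|^2&=2\int w\Im(\bar\Psi\p_{\mathbf n}\Psi)+\int\p_ta\,|\Psi|^2-\ip{[a,\cT]\Psi}\Psi\\
&\quad+2\Re\ip{a(L_\nu\Psi+\e\Delta\Psi)}\Psi .
\end{align*}
Let $J$ be a real multiplier in $\zeta\cdot\mathbf n$, smooth at scale $\ell$, that equals $(\zeta\cdot\mathbf n)^{1/2}$ on the frequency support of $\Psi$. The last two properties of $w$ give $\norm{w^{1/2}J\Psi}_2^2\sim\ell\norm{w^{1/2}\Psi}_2^2$ and
\[
\int w\Im(\bar\Psi\p_{\mathbf n}\Psi)=\norm{w^{1/2}J\Psi}_2^2+\Re\ip{[w,J]J\Psi}\Psi\ge(c\ell-C\ell')\int w|\Psi|^2 .
\]
Next, $|a(y)-a(y')|\les\langle y-y'\rangle^3w(y)^{1/2}w(y')^{1/2}$. So \eqref{eq:ker} and Schur's test give $|\ip{[a,\cT]\Psi}\Psi|\les b\ell\int w|\Psi|^2$. For small $\kappa$ and $b$ the positive term absorbs these errors. Integrate in time.
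\end{proof}

Fix finitely many symbols $\Theta_{\mathbf e}\in C_c^\infty(\R^n)$, indexed by unit vectors $\mathbf e$, that sum to $1$ on $\mathcal A$ and are supported in $\{\xi\cdot\mathbf e\ge|\xi|/2\}$. If $\rho$ is a weight on $\R^n$, its marginal $\bar\rho$ in the direction $\mathbf e$ is a weight of the same speed, and
\begin{equation}\label{eq:marg}
K_\nu*\rho\les\nu^{n-1}(k_\nu*\bar\rho)(t,x\cdot\mathbf e).
\end{equation}

\begin{lem}\label{lem:XW}
If $\phi$ has frequency in $\mathcal A$, then
\[
\norm\phi_E^2+\norm\phi_X^2+\norm\phi_W^2\les\norm{\phi(0)}_2^2+\iint|L\phi|\,(K_1*|\phi|).
\]
\end{lem}

\begin{proof}
The bound in $E$ is the energy estimate, since each $\cT_\mu$ is skew-adjoint. Apply Lemma \ref{lem:flux} with $\ell=1$ to each $\Theta_{\mathbf e}(D)\phi$, and use \eqref{eq:marg}. By \eqref{eq:T2} the commutators with $\Theta_{\mathbf e}(D)$ contribute $\les\sum_\mu b\mu\norm\phi_X^2$. This is absorbed, and the bound in $X$ follows.

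For $W$, take $\rho=K_1*|\phi|^2$, constant in time outside $I$. Then $|\phi|^2\les K_1*\rho$. With $\cT=\sum\cT_\mu$, whose kernel we call $T(x,x')$,
\[
\p_t\rho=-2\nabla\cdot K_1*\Im(\bar\phi\nabla\phi)-2K_1*\Re(\bar\phi\cT\phi)+2K_1*\Re\big(\bar\phi(L\phi+\e\Delta\phi)\big).
\]
The first flux is $O(\rho)$, and the last term has the required $L^1_{t,x}$ bound. By antisymmetry, the middle term at the point $y$ equals
\[
-\int\!\!\int\big(K_1(y-x)-K_1(y-x')\big)T(x,x')\Re\big(\bar\phi(x)\phi(x')\big)\,dx\,dx' .
\]
Write the difference of kernels as an integral of $\nabla K_1$ along a segment. By \eqref{eq:ker}, the result is the divergence of a field that is $O(\rho)$. Thus $\rho$ has speed at most an absolute constant. We fix $\kappa$ so that $1/\kappa$ exceeds this constant and Lemma \ref{lem:flux} holds.
\end{proof}

\begin{lem}\label{lem:L4}
If $L\phi=0$ and $\phi$ has frequency in $\mathcal A$, then $\norm\phi_{L^4_{t,x}}\les\norm{\phi(0)}_2$.
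\end{lem}

\begin{proof}
The function $\Phi(x,y)=\phi(x)\phi(y)$ solves $L\Phi=0$. Let $R_\nu$ be the projection $P_\nu$ in the variable $\xi-\eta$, and $\Phi_\nu=R_\nu\Phi$ for $\nu\le32$. Put
\[
d_\nu=\norm{\Phi_\nu}_E+\norm{\Phi_\nu}_X,\qquad\tilde d_\nu=\sum_{\nu'}\omega(\nu,\nu')^{1/4}d_{\nu'} .
\]
The sum $\sum d_\nu^2$ is finite because $\Phi\in H^1(I;L^2)$. Let $\Gamma\Psi(x)=\Psi(x,x)$, so that $\Gamma\Phi=\phi^2$.

{\bf Step 1:} $\sum\tilde d_\nu^2\les\norm{\phi(0)}_2^4$.

Let $\cM=\cM_0R_\nu$, where $\cM_0$ is convolution with a measure of mass $O(1)$ and first moment $O(1/\nu)$. Then
\[
L_\nu\cM\Phi=\sum_{\mu\le\nu/16}[\cT_\mu,\cM]\Phi-\sum_{\mu>\nu/16}\cM\cT_\mu\Phi ,
\]
and this function has width $\nu$. Only the $\Phi_{\nu''}$ with $\nu''\sim\nu$ enter the first sum, and only those with $\nu''\les\mu$ enter the second. If $\Psi$ has width $\nu'\le\nu$, Lemma \ref{lem:T} gives
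\begin{equation}\label{eq:src}
\begin{aligned}
\iint|L_\nu\cM\Phi||\Psi|&\les b\Big(\sum_{\mu\le\nu}\frac\mu\nu\Big(\frac{\nu'}\mu\Big)^{\frac14}\tilde d_\nu+\sum_{\nu''}\ \sum_{\mu\gtrsim\nu,\nu''}\frac{(\nu'\nu'')^{\frac14}}{\mu^{\frac12}}d_{\nu''}\Big)\norm\Psi_X\\
&\les b(\nu'/\nu)^{1/4}\tilde d_\nu\norm\Psi_X .
\end{aligned}
\end{equation}
Use this in the energy estimate for $\Phi_\nu$. Use it also in Lemma \ref{lem:flux}, with $\ell=1$, $\cM_0=\Theta_{\mathbf e}(D_x)$ and $\mathbf n=(\mathbf e,0)$. By \eqref{eq:marg} and the symmetry in $x,y$, we get
\[
d_\nu^2\les\norm{\Phi_\nu(0)}_2^2+b\,\tilde d_\nu d_\nu .
\]
Summing in $\nu$ and absorbing the last term proves the claim.

{\bf Step 2:} the trace of each piece.

Apply Lemma \ref{lem:flux} with $\ell=\ell'=\nu$, $\cM_0=\Theta_{\mathbf e}((D_x-D_y)/\nu)$, $\mathbf n=(\mathbf e,-\mathbf e)/\sqrt2$ and the stationary weight $k_\nu$. With \eqref{eq:src} this gives $\iint K_\nu(x-y)|\Phi_\nu|^2\les\nu^{n-2}\tilde d_\nu^2$. Now let $\Psi$ be the image of $\Phi_\nu$ under a smooth multiplier in $(\xi-\eta)/\nu$. Arguing as for \eqref{eq:width}, we obtain
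\begin{equation}\label{eq:trace}
\norm{\Gamma\Psi}_{L^2_{t,x}}^2+\sup_{\nu''\ge\nu}\iint K_{\nu''}(x-y)|\Psi|^2\les\nu^{n-2}\tilde d_\nu^2 .
\end{equation}
For $n\ge3$ we sum in $\nu$, and the lemma is proved.

{\bf Step 3:} almost orthogonality for $n=2$.

By Step 1 and Schur's test, it suffices to prove, for $\nu'\le\nu$,
\begin{equation}\label{eq:orth}
\Big|\iint\Gamma\Phi_\nu\,\overline{\Gamma\Phi_{\nu'}}\Big|\les(\nu'/\nu)^{1/5}\tilde d_\nu\tilde d_{\nu'} .
\end{equation}
Put $\Delta_-=(\nabla_x-\nabla_y)^2$, $\Psi=\nu^2\Delta_-^{-1}\Phi_\nu$ and $\Psi'=\Phi_{\nu'}$. Let $\vartheta=\vartheta_0(\nu(x-y))$, where $\vartheta_0$ is a real Schwartz function whose Fourier transform equals $1$ on a large ball. Then $\ip{\Gamma F}{\Gamma G}=\nu^2\ip{\vartheta F}G$ whenever $F,G$ have width $\nu$. If $R$ is a smooth projection to width $\mu\le\nu$, Cauchy--Schwarz gives
\begin{equation}\label{eq:gain}
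|R(\vartheta F)(x,y)|^2\les(\mu/\nu)^2\int K_\mu(h)|F(x-h,y+h)|^2dh .
\end{equation}
So $F\mapsto R(\vartheta F)$ has norm $O(\mu/\nu)$ on $L^2$ and on $X$.

We integrate $\frac d{dt}\ip{\vartheta\Psi}{\Psi'}$ over $I$, using $L_\nu$ for $\Psi$ and $L_{\nu'}$ for $\Psi'$. Since $\Gamma\Delta=\frac12\Delta\Gamma+\frac12\Gamma\Delta_-$, the terms containing $i\Delta$ add up to
\[
\tfrac i2\ip{\Gamma\Phi_\nu}{\Gamma\Phi_{\nu'}}-\tfrac i2\nu^{-2}\ip{\Gamma\Psi}{\Gamma\Delta_-\Psi'} .
\]
The first of these is the term we want. We list the time integrals of all the others, in units of $\tilde d_\nu\tilde d_{\nu'}$.
\begin{itemize}
\item The second term above is $O((\nu'/\nu)^2)$ by \eqref{eq:trace}.
\item The boundary terms and the terms containing $\e\Delta$ are $O(\nu'/\nu)$ by \eqref{eq:gain}.
\item $\ip{\vartheta L_\nu\Psi}{\Psi'}$ is $O((\nu'/\nu)^{1/4})$ by \eqref{eq:src}.
\item $\ip{\vartheta\Psi}{L_{\nu'}\Psi'}$ is $O(\nu'/\nu)$ by \eqref{eq:gain} and \eqref{eq:src}, as $L_{\nu'}\Psi'$ has width $\nu'$.
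\item For $\mu\le\nu'/16$ the two terms containing $\cT_\mu$ combine, up to sign, into $\ip{[\vartheta,\cT_\mu]\Psi}{\Psi'}$. We have $|\nabla\vartheta|\les\nu^{-1}K_\nu(x-y)$. So \eqref{eq:ker} and \eqref{eq:trace} bound this commutator term by $O(\mu/\nu)$, for every $\mu$.
\item For $\nu'/16<\mu\le\nu/16$ only $\ip{\vartheta\cT_\mu\Psi}{\Psi'}$ occurs. It is $O((\nu'/\mu)^{1/4})$ by \eqref{eq:T1}. It also equals $\ip{[\vartheta,\cT_\mu]\Psi}{\Psi'}-\ip{\vartheta\Psi}{\cT_\mu\Psi'}$. This is $O(\mu/\nu)$ by the previous item, \eqref{eq:T1} and \eqref{eq:gain}, as $\cT_\mu\Psi'$ has width $\mu$.
\end{itemize}
Finally $\sum_\mu\min(\mu/\nu,(\nu'/\mu)^{1/4})\les(\nu'/\nu)^{1/5}$, which proves \eqref{eq:orth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
On functions with frequency in $\mathcal A$, the equation $L\phi=G$ is a linear ordinary differential equation. Time reversal and conjugation turn $L^*$ into an operator of the same form. So Lemma \ref{lem:L4} and duality show that a solution of $Lv=G$ with zero data satisfies $\norm v_{L^\infty_tL^2_x}\les\norm G_{L^{4/3}_{t,x}}$.

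Let $C_*$ be the best constant in $\norm v_{L^4_{t,x}}\le C_*\norm G_{L^{4/3}_{t,x}}$ over all subintervals of $I$. It is finite by Bernstein's inequality. As in \cite{CK}, cut the interval into two parts carrying equal shares of $\iint|G|^{4/3}$. Then $v$ is the sum of the solutions with zero data on the two parts and a homogeneous solution on the second part. This gives $C_*\le2^{-1/2}C_*+C$, so $C_*\les1$. Lemma \ref{lem:XW} and Bernstein's inequality now give $\norm v_S\les\norm G_{L^{4/3}_{t,x}}$.

The same holds for $L^*v=G$, $v(T)=0$. Pairing this $v$ with $\phi$ yields
\[
\norm\phi_{L^4_{t,x}}\les\norm{\phi(0)}_2+\norm{L\phi}_N .
\]
With Lemma \ref{lem:XW} we obtain the same bound for $\norm\phi_S$, which is finite by \eqref{eq:short}. For $\phi$ as in the proposition, $L\phi=(\p_t-z\Delta+B\cdot\nabla)\phi+\frac12(\nabla\cdot B)\phi$. By \eqref{eq:adm},
\begin{equation}\label{eq:divB}
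\norm{(\nabla\cdot B)\phi}_N\les\sum_\mu b\mu\norm\phi_X\les b\norm\phi_S ,
\end{equation}
and this term is absorbed.
\end{proof}

\section{Nonlinear estimates}

In this section $\e>0$, and $s$ is a regular solution on $I$ with $\sup_t[s(t)]_\infty\le\delta$. Here $\delta=\delta(n)$ is small.

A frame is a field $e=e_1+ie_2$, where $e_1$ is a unit tangent vector at $s$ and $e_2=s\times e_1$. A tangent field $V$ is represented by $\phi=e\cdot V$, so that $V=\Re(\bar e\phi)$. Put
\[
\psi_\alpha=e\cdot\p_\alpha s,\qquad A_\alpha=e_2\cdot\p_\alpha e_1,\qquad\DD_\alpha=\p_\alpha+iA_\alpha .
\]
We write $\psi$ and $A$ for the spatial components. Direct computation gives
\begin{gather*}
\p_\alpha e=-\psi_\alpha s-iA_\alpha e,\qquad\DD_\alpha\psi_\beta=\DD_\beta\psi_\alpha,\\
\p_\alpha A_\beta-\p_\beta A_\alpha=\Im(\psi_\alpha\bar\psi_\beta)=-s\cdot(\p_\alpha s\times\p_\beta s).
\end{gather*}
Equation \eqref{eq:LLG} reads $\psi_t=z\DD_l\psi_l$. If $s$ belongs to a family of solutions with parameter $\theta$, then $\phi=e\cdot\p_\theta s$ therefore solves
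\begin{equation}\label{eq:lin}
\DD_t\phi=z\big(\DD_l\DD_l\phi+i\Im(\phi\bar\psi_l)\psi_l\big)+f,\qquad f=(\p_\theta\e)\,e\cdot\Delta s .
\end{equation}
In particular each $\psi_j$ solves \eqref{eq:lin} with $f=0$.

\begin{lem}[The frame]\label{lem:frame}
Let $U=P_{\le r}s$. There is a smooth frame, unique up to a constant phase, with
\begin{equation}\label{eq:A}
A_\alpha=\sum_\mu A_\alpha^\mu,\qquad A_\alpha^\mu=-\int_{\mu/2}^\mu\frac{U\cdot(\p_rU\times\p_\alpha U)}{|U|^3}\,dr .
\end{equation}
It belongs to $W^{1,\infty}(I;\cE^k)$ for every $k$, and at each time
\begin{equation}\label{eq:e}
\norm{P_\la e}_2\les_k\sum_\mu\min(1,\mu/\la)^k\norm{P_\mu s}_2 .
\end{equation}
For $0\le a\le2$ and $p\in\{2,\infty\}$, the sequences
\[
x_\la=\la^{\frac n2-1+a}\norm{P_\la\psi}_{L^p_tL^2_x},\qquad y_\la=\la^{\frac n2+a}\norm{P_\la s}_{L^p_tL^2_x}
\]
satisfy $x^*\sim y^*$. The same is true at a fixed time.
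\end{lem}

\begin{proof}
Let $\sigma=U/|U|$. Choose any smooth frame for $s=\sigma(\infty)$, and extend it to $0<r\le\infty$ by $\p_re=-(e\cdot\p_r\sigma)\sigma$. Then $A_r=0$. By the curvature identity, $\p_rA_\alpha$ is the integrand in \eqref{eq:A}, with its sign.

As $r\to0$, all space-time derivatives of positive order of $\sigma$ and $r\p_r\sigma$ are $O(r^{1/2})$, because $\p_t^js\in L^{2n}$ for $j\geq1$. So $A_\alpha(r)$ converges smoothly to a one-form on $I\times\R^n$. This form is closed, since the curvature of $\sigma(r)$ tends to zero. A rotation independent of $r$ removes it, and \eqref{eq:A} follows.

Now $|\nabla^kA(r)|\les r^{k+1}$, and hence $|\nabla^ke(r)|\les r^k$. The proof of \eqref{eq:moll} then gives \eqref{eq:e}, so $e$ is regular and $[e]_\infty\les\delta$. With constants depending on $s$, we have $\norm{A_t^\mu}_\infty\les\min(\mu^{1/2},\mu^{-1})$ and $\norm{\nabla^kA_t^\mu}_2\les\mu^k\norm{P_{\sim\mu}s}_2$. Thus $A_t$ and $\p_te$ are regular too.

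By \eqref{eq:prod}, $\norm{P_{\le\la}\psi}_\infty\les\delta\la$. In $\nabla s=\Re(\bar e\psi)$, use \eqref{eq:prod} for the frequencies $\gtrsim\la$ of $\psi$. For the lower ones, replace $e$ by $P_{\sim\la}e$ and use \eqref{eq:e}. This gives
\[
\norm{P_\la\nabla s}_2\les\sum_{\mu\gtrsim\la}(\la/\mu)^{\frac n2}\norm{P_\mu\psi}_2+\delta\la\sum_\mu\min(1,\mu/\la)^{n+3}\norm{P_\mu s}_2 .
\]
Hence $y^*\les x^*+\delta y^*$, and $y^*$ is finite by regularity. The same argument for $\psi=e\cdot\nabla s$ gives $x^*\les y^*$.
\end{proof}

We use this frame from now on. Define
\begin{gather*}
G_\mu=K_\mu*(|P_{\sim\mu}\nabla s|+|P_\mu\psi|),\qquad H_\mu=K_\mu*|P_{\le2\mu}\nabla s|,\\
H'_\mu=K_\mu*|\psi|+\e\mu^{-1}K_\mu*|\psi|^2 .
\end{gather*}
Then $H_\mu\les\min(\delta\mu,H'_\mu)$. For $\mu/2\le r\le\mu$ we have
\[
|\nabla^k\p_rU|\les\mu^{k-2}\min(G_\mu,H_\mu),\quad|\nabla^{k+1}U|\les\mu^kH_\mu,\quad|\nabla^k\p_tU|\les\mu^{k+1}H'_\mu ,
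\]
where the last bound comes from \eqref{eq:div}. Therefore
\begin{equation}\label{eq:Abd}
|\nabla^kA^\mu|\les\mu^{k-1}\min(G_\mu,H_\mu)H_\mu,\qquad|\nabla^kA_t^\mu|\les\mu^kG_\mu H'_\mu .
\end{equation}

In the next two lemmas we make the bootstrap assumption
\begin{equation}\label{eq:boot}
\sup_t[s(t)]_\infty+\sup_\la\la^{\frac n2-1}\norm{P_\la\psi}_{S_\la}\le\delta .
\end{equation}
We also put $Y=\sup_\la\la^{n/2+1}\norm{P_\la\psi}_{S_\la}$, which is finite by \eqref{eq:short}.

\begin{lem}\label{lem:mult}
Under \eqref{eq:boot},
\begin{gather}
H_\mu\les\sum_\nu\min(1,\mu/\nu)\big(K_\mu*|P_\nu\psi|^2\big)^{1/2},\label{eq:H}\\
\norm{G_\mu}_{M_\la}\les\min\Big\{\delta(\mu/\la)^{\frac12},\ \min(\delta,Y\mu^{-2})(\la/\mu)^{\frac{n-1}2}\Big\},\qquad\norm{H'_\mu}_{M_\la}\les\delta .\label{eq:M}
\end{gather}
\end{lem}

\begin{proof}
Write $\nabla s=\sum_\nu\Re(\bar eP_\nu\psi)$. The terms with $\nu\les\mu$ clearly obey \eqref{eq:H}. For $\nu\gg\mu$, replace $e$ by $P_{\sim\nu}e$. Then use Cauchy--Schwarz and $K_\mu*|P_{\sim\nu}e|^2\les(\mu/\nu)^n$. This proves \eqref{eq:H}.

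Use \eqref{eq:bil} when $\mu\le\kappa^2\la$ or $\la\le\kappa^2\mu$, and the $L^4$ norms otherwise. We get
\[
\norm{P_\mu\psi}_{M_\la}\les\min\big\{(\mu/\la)^{\frac12},(\la/\mu)^{\frac{n-1}2}\big\}\,\mu^{\frac n2-1}\norm{P_\mu\psi}_{S_\mu}.
\]
Thus $P_\mu\psi$ obeys the bounds claimed for $G_\mu$, and $\norm\psi_{M_\la}\les\delta$. The first bound for $P_\mu\nabla s$ follows from \eqref{eq:H}. For the second, the terms $\bar eP_\nu\psi$ with $\nu\gtrsim\mu$ are summed directly. Those with $\nu\ll\mu$ contribute at most
\[
\norm{P_{\sim\mu}e}_{L^\infty_tL^2_x}\sum_{\nu\ll\mu}\norm{P_\nu\psi}_{L^4_tL^\infty_x}\,\la^{\frac{n-1}2}\les\min(\delta,Y\mu^{-2})\,\mu^{-\frac n2}\mu^{\frac12}\la^{\frac{n-1}2},
\]
by Lemma \ref{lem:frame} with $a=0$ and $a=2$.

It remains to treat the second part of $H'_\mu$. We have $\mu^{-1}K_\mu*|P_{\le\mu}\psi|^2\les K_\mu*|\psi|$. Interpolating the first two norms in $S_\nu$ gives $\norm{P_\nu\psi}_{L^4_tL^2_x}\les\delta\e^{-1/4}\nu^{(1-n)/2}$. Hence
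\[
\e\mu^{-1}\norm{K_\mu*|P_{>\mu}\psi|^2}_{L^2_tL^\infty_x}\les\e\mu^{n-1}\norm{P_{>\mu}\psi}_{L^4_tL^2_x}^2\les\delta^2 ,
\]
and the $L^2_tL^\infty_x$ norm controls the $M_\la$ norm.
\end{proof}

\begin{lem}[Nonlinear estimate]\label{lem:non}
Assume \eqref{eq:boot}. Let $\phi$ solve \eqref{eq:lin} and lie in every $W^{1,\infty}(I;\cF^k)$. For each $\la$ there is a field $B$, admissible of size $O(\delta^2)$ after rescaling $\la$ to $1$, such that
\begin{equation}\label{eq:non}
\norm{(\p_t-z\Delta+B\cdot\nabla)P_\la\phi-P_\la f}_{N_\la}\les\delta^2\sum_{\la'}\omega(\la,\la')^{\frac{n-1}2}\norm{P_{\la'}\phi}_{S_{\la'}} .
\end{equation}
If $\phi=\psi_j$, the left side is also $\les\delta^2Y\la^{-n/2-1}$. Consequently,
\begin{equation}\label{eq:linest}
\norm{P_\la\phi}_{S_\la}\les\sup_{\la'}\omega(\la,\la')^{\frac n2-\frac58}\big(\norm{P_{\la'}\phi(0)}_2+\norm{P_{\la'}f}_{N_{\la'}}\big).
\end{equation}
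\end{lem}

\begin{proof}
Take $\la=1$. Equation \eqref{eq:lin} has the form
\[
(\p_t-z\Delta)\phi=(2i\e-2)A\cdot\nabla\phi+\cV_1\phi+\cV_2\bar\phi+f ,
\]
where $\cV_1,\cV_2$ are linear combinations of $A_t$, $\nabla\cdot A$, $|A|^2$ and quadratic terms in $\psi,\bar\psi$. Group each product according to its larger dyadic index. By \eqref{eq:Abd}, each of these potentials is a sum $\cV=\sum_\mu\cV^\mu$ with
\[
|\nabla^k\cV^\mu|\les\mu^kG_\mu H'_\mu .
\]

{\bf Step 1:} the potentials.

Consider $P_1(\cV^\mu P_{\la'}\phi)$, and let $\ell=\min(1,\la')$, $\Lambda=\max(1,\la')$. Test against $v\in S$. Of the two functions $v$ and $P_{\la'}\phi$, pair the one belonging to $S_\ell$ with $G_\mu$, and the other with $H'_\mu$. If $\la'\sim1$, then \eqref{eq:M} gives $\delta^2\omega(\mu,1)^{1/2}\norm{P_{\la'}\phi}_{S_{\la'}}$, which is summable in $\mu$. If $\la'\not\sim1$, we may replace $\cV^\mu$ by $P_{\sim\Lambda}\cV^\mu$. This gives
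\begin{equation}\label{eq:pot}
\norm{P_1(\cV P_{\la'}\phi)}_N\les\delta\sum_\mu\min(1,\mu/\Lambda)^{n+3}\norm{G_\mu}_{M_\ell}\norm{P_{\la'}\phi}_{S_{\la'}} .
\end{equation}
By \eqref{eq:M} the sum over $\mu$ is $\les\delta(\ell/\Lambda)^{(n-1)/2}$, as required.

{\bf Step 2:} reduction of the magnetic term.

By \eqref{eq:Abd}, the same argument handles $P_1(A^\mu\cdot\nabla P_{\la'}\phi)$ if $\la'\not\sim1$ or $\mu>1/16$. Let $A^{lo}=\sum_{\mu\le1/16}A^\mu$. The commutator $[P_1,A^{lo}]$ and the field $(1-P_{\le1/16})A^{lo}$ are bounded by averages of translates of $\sum_\mu|\nabla A^\mu|$. So they too are handled as in Step 1. Since $\norm{A^{lo}}_\infty\les\delta^2$, the term with the factor $\e$ satisfies
\[
\norm{\e(P_{\le1/16}A^{lo})\cdot\nabla P_1\phi}_N\les\delta^2\sqrt\e\norm{P_1\phi}_{L^2_{t,x}} .
\]
We are left with $2(P_{\le1/16}A^{lo})\cdot\nabla P_1\phi$.

{\bf Step 3:} construction of $B$.

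Write $P_{\le1/16}A^{lo}=\sum_{\mu\le1/16}a^\mu$, where $a^\mu=P_{\le\mu}A^\mu+\sum_{\mu'<\mu}P_\mu A^{\mu'}$. For $\mu'<\mu$ we have $H_{\mu'}\les(\mu/\mu')H_\mu$. So \eqref{eq:Abd} with $k=0$ and $k=4$ gives $|a^\mu|\les\mu^{-1}K_\mu*H_\mu^2\les\delta^2\mu$. By \eqref{eq:H} and Cauchy--Schwarz,
\[
|a^\mu|\les\mu^{-1}\sum_{\mu'}\min\big\{(\mu/\mu')^{\frac14},(\mu/\mu')^{\frac32}\big\}K_\mu*|P_{\mu'}\psi|^2 .
\]
Split $a^\mu=a_1^\mu+a_2^\mu$ pointwise, in proportion to the parts $\mu'\le\kappa^2$ and $\mu'>\kappa^2$ of this sum. Put $B_\mu=2P_{\le2\mu}a_1^\mu$, and note that $P_{\le2\mu}a^\mu=a^\mu$.

The $L^4$ bound in \eqref{eq:boot} gives $\norm{a_2^\mu}_{L^2_{t,x}}\les\delta^2\mu^{1/2}$. Hence the $a_2^\mu$ contribute $\les\delta^2\norm{P_1\phi}_{L^4_{t,x}}$ to \eqref{eq:non}. For $\nu\le\mu$, \eqref{eq:bil} and \eqref{eq:boot} give
\begin{align*}
\iint(K_\nu*|B_\mu|)|v|^2&\les\delta^2\mu^{-1}\sum_{\mu'\le\kappa^2}(\mu/\mu')^{\frac14}\min(\nu,\mu')\norm v_X^2\\
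&\les\delta^2(\nu/\mu)^{\frac34}\norm v_X^2 .
\end{align*}
Thus $B$ is admissible, and \eqref{eq:non} is proved.

{\bf Step 4:} the consequences.

If $\phi=\psi_j$, the terms with $\la'\gtrsim1$ are $\les\delta^2Y$. For $\la'\ll1$, insert the bound of \eqref{eq:M} that contains $Y$ into \eqref{eq:pot}. This gives $\delta^2Y\sum_{\la'\ll1}(\la')^{1/2}\les\delta^2Y$.

Finally, let $Z_\la=\sup_{\la'}\omega(\la,\la')^{n/2-5/8}\norm{P_{\la'}\phi}_{S_{\la'}}$. It is finite by \eqref{eq:short}. The right side of \eqref{eq:non} is $\les\delta^2Z_\la$. Proposition \ref{prop:lin} then bounds $Z_\la$ by the right side of \eqref{eq:linest} plus $C\delta^2Z_\la$, and we absorb the last term.
\end{proof}

\begin{prop}\label{prop:apriori}
There is $\delta_1=\delta_1(n)>0$ with the following property. If $0<\e\le1$ and $s_0$ is regular with $[s_0]_\infty\le\delta_1$, then the solution is global and \eqref{eq:boot} holds on every $[0,T]$. Moreover,
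\begin{equation}\label{eq:env}
\la^{\frac n2-1}\norm{P_\la\psi}_{S_\la}+\la^{\frac n2}\norm{P_\la s}_{L^\infty_tL^2_x}+\sqrt\e\la^{\frac n2+1}\norm{P_\la s}_{L^2_{t,x}}\les c_\la[s_0],
\end{equation}
and $\norm{\nabla s}_{L^\infty_{t,x}}\les1+\sup_\la\la^{n/2+2}\norm{P_\la s_0}_2$.
\end{prop}

\begin{proof}
Suppose \eqref{eq:boot} holds on $[0,T]$. Lemma \ref{lem:frame} gives $\norm{P_\la\psi(0)}_2\les\la^{1-n/2}c_\la[s_0]$. Since $\frac n2-\frac58\geq\frac n2-1+\frac14$, \eqref{eq:linest} gives the first bound in \eqref{eq:env}. Lemma \ref{lem:frame} with $(a,p)=(0,\infty)$ and $(1,2)$ gives the other two. So the left side of \eqref{eq:boot} is in fact at most $C\delta_1$.

Fix a compact interval of existence. By \eqref{eq:short} and regularity, lengthening $[0,T]$ by $\tau\le1$ within this interval increases the left side of \eqref{eq:boot} by at most $C\delta_1+C(s)\tau^{1/2}$. Take $\delta_1\ll\delta$ and $\tau$ small. Starting from $T=0$, finitely many steps prove \eqref{eq:boot} on the whole interval.

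Proposition \ref{prop:lin} and Lemma \ref{lem:non} give $Y\les\sup_\la\la^{n/2+1}\norm{P_\la\psi(0)}_2+\delta^2Y$. By Lemma \ref{lem:frame} with $a=2$, we get $Y\les\sup_\la\la^{n/2+2}\norm{P_\la s_0}_2$. Since $\norm{P_\la\psi}_\infty\les\min(\delta\la,Y\la^{-1})$, the gradient bound follows. By Lemma \ref{lem:local} the solution is global.
\end{proof}

\section{The limit behaviour}

Choose $\delta_0\ll\delta_1$, and write $c_\la=c_\la[s_0]$. Consider first a family of regular solutions as in Proposition \ref{prop:apriori}. If $\e$ is fixed, \eqref{eq:linest} and \eqref{eq:prod} give
\begin{equation}\label{eq:var}
\norm{\p_\theta s(t)}_2\les\norm{\p_\theta s_0}_2,\qquad
\norm{\p_\theta s(t)}_{\dot B^{n/2-1}_{2,\infty}}\les\norm{\p_\theta s_0}_{\dot B^{n/2-1}_{2,\infty}} .
\end{equation}
If instead $s_0$ is fixed and $\theta=\e$, then $f=e\cdot\Delta s$ in \eqref{eq:lin}. By \eqref{eq:prod} and \eqref{eq:env}, on $[0,t]$ we have
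\[
\norm{P_\la f}_{N_\la}\le t^{1/2}\norm{P_\la f}_{L^2_{t,x}}\les(t/\e)^{1/2}\la^{1-\frac n2}c_\la .
\]
By \eqref{eq:linest} and \eqref{eq:prod}, $\norm{P_\la\p_\e s(t)}_2$ obeys the same bound. Integrate in $\e$, and put $\tau=\sqrt t\,|\sqrt\e-\sqrt{\e'}|$. With \eqref{eq:env} and Bernstein's inequality we obtain
\begin{equation}\label{eq:rate}
\la^{\frac n2}\norm{P_\la(s^\e-s^{\e'})(t)}_2\les\min(1,\la\tau)c_\la,\qquad\norm{(s^\e-s^{\e'})(t)}_{2n}\les\tau^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\bf Step 1:} construction, and the bounds in (a) and (c).

Let $s_0\in\mathcal D$, and let $\sigma(r)$ be its mollification from Lemma \ref{lem:moll}. For $\e>0$ let $s^\e_r$ be the regular solution with datum $\sigma(r)$. By \eqref{eq:var}, $\norm{r\p_rs_r^\e}_{L^\infty_tL^2_x}\les\delta_0r^{-n/2}$. So $s_r^\e$ has a limit $s^\e$ as $r\to\infty$, and
\begin{equation}\label{eq:approx}
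\norm{s^\e-s_r^\e}_{L^\infty_tL^2_x}\les\delta_0r^{-n/2}.
\end{equation}
For regular $s_0$ this limit is the regular solution, by Lemma \ref{lem:local}.

The bounds \eqref{eq:rate}, and the bounds for $s$ in \eqref{eq:env}, pass to the limit. By \eqref{eq:rate}, $s^\e$ has a limit $s^0$ as $\e\to0$, and these bounds persist for $\e=0$. Taking $\ell^q$ norms gives (c) and the estimate in (a).

Test \eqref{eq:M} with $\la=1$ against time-independent Schwartz functions of frequency $\le1$. For any ball $\mathcal B$, the regular solutions satisfy
\[
\norm{P_{>\mu}\nabla s}_{L^2([0,T]\times\mathcal B)}\le C(T,\mathcal B)\,\mu^{-1/2}.
\]
So in both limits the gradients converge in $L^2_{loc}$, and the limits solve \eqref{eq:div}.

{\bf Step 2:} proof of (b).

Assume $0<\norm{s_0-s_0'}_2<\infty$, and choose $r$ with $r^{n/2}\norm{s_0-s_0'}_2=\delta_0$. Let $u_\theta=(1-\theta)s_0+\theta s_0'$. For $r'\le r$, Bernstein's inequality gives $|P_{\le r'}(u_\theta-s_0)|\les\delta_0$. So Lemma \ref{lem:moll} applies to $u_\theta$. The maps $P_{\le r}u_\theta/|P_{\le r}u_\theta|$ form a path of small regular data that joins the two mollifications. Its length in $L^2$ is $\les\norm{s_0-s_0'}_2$. Now \eqref{eq:var} and \eqref{eq:approx} give (b) for $\e>0$. The case $\e=0$ follows by Fatou's lemma.

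{\bf Step 3:} smooth data.

Let $s_0\in Q+H^\infty$. By (b) and Proposition \ref{prop:apriori}, $\norm{s^\e-Q}_2$ and $\norm{\nabla s^\e}_\infty$ are bounded uniformly in $t$ and $\e>0$. Commuting derivatives in \eqref{eq:lin} shows that $(\DD_t-z\DD_l\DD_l)\DD^k\psi$ is a sum of products of three factors $\DD^{k_i}\psi$ or their conjugates, with $k_1+k_2+k_3=k$. Integration by parts gives the covariant interpolation inequality
\[
\norm{\DD^j\psi}_{2k/j}\les\norm\psi_\infty^{1-j/k}\norm{\DD^k\psi}_2^{j/k}.
\]
Hence $\frac d{dt}\norm{\DD^k\psi}_2^2\les\norm\psi_\infty^2\norm{\DD^k\psi}_2^2$, uniformly in $\e$. So $s^\e-Q$ is bounded in every $H^k$ on bounded time intervals, and $s^0\in C([0,\infty);Q+H^\infty)$. Schr\"odinger maps in this class are unique \cite{McG,BIKT}.

{\bf Step 4:} proof of (d).

Each $P_\la s^\e$ is continuous in time with values in $L^2$, and $c\in\ell^q$. So continuity in time follows from \eqref{eq:env}. The inviscid limit follows from \eqref{eq:rate} by dominated convergence.

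Let $s_j=\cS_{\e_j}s_{0,j}$ and $s=s^\e$. We have $c[s_{0,j}]\to c[s_0]$ in $\ell^q$. By \eqref{eq:env} it suffices to prove, uniformly on $[0,T]$, that $s_j\to s$ in $L^2_{loc}$ and that $P_\la(s_j-s)\to0$ in $L^2$ for each $\la$. By \eqref{eq:rate} and \eqref{eq:approx}, we may assume that $\e_j=\e>0$. For the same reason we may replace the data by their mollifications $U_j/|U_j|$, where $U_j=P_{\le r}s_{0,j}$ and $r$ is fixed. The solutions are then bounded in every $C^1([0,T];\cE^k)$. By Arzel\`a--Ascoli and uniqueness they converge locally uniformly to $s$.

It remains to show that $P_\la\p_ls_j(t)$ is tight in $L^2$. Let $\gamma>0$. Since $q<\infty$, there is $w\in C_c^\infty$ within $\gamma$ of $P_{\le r}\p_ls_0$ in $\dot B^{n/2-1}_{2,\infty}$. Let $V_j$ be the derivative at $\theta=0$ of the solution with datum $(U_j+\theta w)/|U_j+\theta w|$. Then $e\cdot(\p_ls_j-V_j)$, taken in the frame of $s_j$, solves \eqref{eq:lin} with $f=0$. As in \eqref{eq:var}, for large $j$,
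\[
\norm{P_\la(\p_ls_j-V_j)}_{L^\infty_tL^2_x}\le C(\la,r)\gamma .
\]
On the other hand, $V_j$ solves \eqref{eq:linpar} with $F=0$, uniformly bounded coefficients, and data supported in a fixed ball. A weighted energy estimate bounds $\norm{\langle x\rangle V_j(t)}_2$ uniformly in $j$ and $t\le T$. This proves tightness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
If $\la^{n/2}\norm{P_\la s_0}_2\to0$ as $\la\to\infty$, then $c_\la\to0$ too, and \eqref{eq:rate} gives convergence.

For the converse, first take a regular solution. The energy identity for $P_\la\psi$, together with \eqref{eq:non}, \eqref{eq:divB} and \eqref{eq:env}, gives
\[
\norm{P_\la\psi(0)}_2^2\le\norm{P_\la\psi(t)}_2^2+C\big(\delta^2+\min(1,\e t\la^2)\big)\la^{2-n}c_\la^2 .
\]
Take envelopes, use Lemma \ref{lem:frame}, and absorb the term $\delta c_\la$. We get
\[
c_\la\les c_\la[s^\e(t)]+(\e t\la^2)^{1/8}.
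\]
This passes to the limits \eqref{eq:approx} and \eqref{eq:rate}. Hence $c_\la\les c_\la[s^0(t)]$ for all $s_0\in\mathcal D$ and all $t$. By \eqref{eq:env}, on the other hand,
\[
\frac1T\int_0^Tc_\la[s^\e(t)]^2dt\les\sum_\mu\omega(\la,\mu)^{1/2}\min\big(1,(\e T\mu^2)^{-1}\big)\les(\e T\la^2)^{-1/4}.
\]
Therefore, for every $\la$,
\[
\sup_{t\le T}[s^\e(t)-s^0(t)]_\infty\ge C^{-1}c_\la-C(\e T\la^2)^{-1/8}.
\]
Letting $\la\to\infty$ proves the first assertion. For the second, we may assume $[s_0]_\infty>0$. Fix $\la$ with $c_\la\ge[s_0]_\infty/2$, and take $K=\e T$ large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ss}]
Let $s_0=\Omega(x/|x|)$. By homogeneity, $[s_0]_\infty=\norm{P_1s_0}_2$. This is $\les\norm{\Omega-Q}_{C^n}$ for any constant $Q$, because $|\nabla^ns_0|\les|x|^{-n}\norm{\Omega-Q}_{C^n}$. So $s_0\in\mathcal D$. The construction of $\cS_\e$ commutes with scaling, hence $s^\e$ is self-similar. The bound on the profiles is Theorem \ref{thm:main}(c) at $t=1$.
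\end{proof}

\end{document}
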